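# A converse to Keller's theorem on triangulated orbit categories

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be a finite-dimensional algebra over a field and $F$ an autoequivalence of $D^b(\operatorname{mod}A)$ whose orbit category is Hom-finite. We prove that if the orbit category admits a triangulated structure, or merely has weak kernels, then $A$ is piecewise hereditary. This proves the Amiot–Oppermann conjecture on cluster categories and Stai's conjecture on periodic derived categories. It also solves a problem going back to Skowroński (1987): the push-down functor from the repetitive algebra to the trivial extension is dense if and only if $A$ has finite strong global dimension.

## 1. Introduction

Let $A$ be a finite-dimensional algebra over a field $k$, and put $\mathcal D=D^b(\operatorname{mod}A)$. The algebra is *piecewise hereditary* if $\mathcal D$ is triangle equivalent to $D^b(\mathcal H)$ for a hereditary abelian category $\mathcal H$. Its *strong global dimension* is the supremum of the lengths of the indecomposable minimal bounded complexes of finitely generated projectives. Happel and Zacharia [HZ] proved that it is finite exactly when $A$ is piecewise hereditary. Alvares, Le Meur and Marcos [ALM] computed it in that case.

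For a $k$-linear triangle autoequivalence $F$ of $\mathcal D$, the *orbit category* $\mathcal D/F$ has the objects of $\mathcal D$ and the morphism spaces
$$\operatorname{Hom}_{\mathcal D/F}(X,Y)=\bigoplus_{t\in\mathbb Z}\operatorname{Hom}(X,F^tY).$$
As usual, we treat $F$ as an automorphism. It is *standard* if it is the derived tensor product with a complex of bimodules. When $F$ is standard and $\mathcal D/F$ is Hom-finite, Keller [K] embeds $\mathcal D/F$ in a *triangulated hull*. His main theorem shows that the two coincide for piecewise hereditary algebras. Three open problems ask for a converse.

**Trivial extensions.** Write $(-)^*$ for the $k$-dual. Skowroński [Sk] proved that $A$ has finite strong global dimension if and only if its repetitive algebra $\widehat A$ is locally support-finite. In that case the push-down functor $\operatorname{mod}\widehat A\to\operatorname{mod}(A\ltimes A^*)$ is dense. He asked when density holds in general, and [KSYZ, Problem 2] asks whether it forces finite strong global dimension. Assem and Skowroński [AS] proved this for tame $\widehat A$. The general question is recorded as open in [ALM].

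**Cluster categories.** Amiot and Oppermann [AO] conjectured that the functor from $\mathcal D$ to the cluster category of a $\tau_2$-finite algebra $A$ is dense only if $A$ is piecewise hereditary. They proved this when the quiver of $A$ has an oriented cycle. They also proved it for connected $A$ when some indecomposable object is fractionally Calabi–Yau of dimension different from $1$.

**Periodic complexes.** Stai [St1, St2] conjectured, for $A$ of finite global dimension, that $\mathcal D/[n]$ is triangulated only if $A$ is piecewise hereditary. He proved this for stably hereditary algebras and gentle one-cycle algebras.

We prove the converse for all algebras and all autoequivalences with Hom-finite orbit category. Recall that a *weak kernel* of $f$ is a morphism $z$ such that $fz=0$ and every $x$ with $fx=0$ factors through $z$.

**Theorem A.** *Let $A$ be a finite-dimensional algebra over any field, and let $F$ be an autoequivalence of $\mathcal D$ such that $\mathcal D/F$ is Hom-finite. If $\mathcal D/F$ has weak kernels, then $A$ is piecewise hereditary.*

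*If $F$ is standard, the following are equivalent:*

1. *$A$ is piecewise hereditary;*
2. *$\mathcal D/F$ coincides with its triangulated hull;*
3. *the additive category $\mathcal D/F$ admits a triangulated structure;*
4. *$\mathcal D/F$ has weak kernels.*

This settles all three problems.

**Theorem B.** *Let $k$ be algebraically closed.*

1. *The push-down functor $\operatorname{mod}\widehat A\to\operatorname{mod}(A\ltimes A^*)$ is dense if and only if $A$ has finite strong global dimension.*
2. *If $A$ is $\tau_2$-finite, the functor from $\mathcal D$ to the cluster category of $A$ is dense if and only if $A$ is piecewise hereditary.*
3. *If $A$ has finite global dimension and $n\geq1$, then $\mathcal D/[n]$ is triangulated if and only if $A$ is piecewise hereditary.*

Call a module over a graded algebra *gradable* if it underlies a graded module.

**Theorem C.** *Let $\Lambda=\bigoplus_{i\ge0}\Lambda_i$ be a finite-dimensional graded self-injective algebra over an algebraically closed field, with $\operatorname{gl.dim}\Lambda_0<\infty$. The following are equivalent:*

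1. *every finite-dimensional $\Lambda$-module is gradable;*
2. *the stable category $\underline{\operatorname{mod}}^{\mathbb Z}\Lambda$ is triangle equivalent to $D^b(\mathcal H)$ with $\mathcal H$ hereditary;*
3. *the difference between the highest and lowest degrees of an indecomposable finite-dimensional graded module is bounded.*

Here is the idea of the proof. If $A$ is not piecewise hereditary, [HZ] gives arbitrarily long indecomposable complexes, but they need not repeat any pattern. In §3 we show how to steer the upper end of such a complex along a path in $\mathcal D$, while keeping prescribed information at its lower end up to a bounded shift. In §4 we use this to make the two ends fit together after applying a power of $F$. The result is an infinite periodic complex. In §5 we express it as the cone of a morphism coming from $\mathcal D/F$, and show that this morphism has no weak kernel. The use of paths and indecomposable cones is inspired by [CR] and [HZ].

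## 2. Preliminaries

The category $\mathcal D$ is Hom-finite and Krull–Schmidt. We use the standard t-structure, with subcategories $\mathcal D^{\le a}$, $\mathcal D^{>a}$ and truncations $\tau_{\le a}$, $\tau_{>a}$. Two elementary facts will be used often.

- In a triangle $X\to Y\to Z\to X[1]$ with $Z\in\mathcal D^{>a}$, we have $\tau_{\le a}X\cong\tau_{\le a}Y$.
- For an autoequivalence $\Phi$, the inclusion $\Phi\mathcal D^{\le a}\subseteq\mathcal D^{\le b}$ is equivalent to $\Phi^{-1}\mathcal D^{>b}\subseteq\mathcal D^{>a}$. Given $a$, it holds for some $b$, because there are only finitely many simple modules.

**Lemma 1.** *Suppose that $A$ is connected and $\mathcal D/F$ is Hom-finite. Then $\operatorname{gl.dim}A<\infty$. After possibly replacing $F$ by $F^{-1}$, we have $F^n\mathcal D^{\le0}\subseteq\mathcal D^{\le-1}$ for some $n\ge1$.*

*Proof.* Let $S=\bigoplus S_i$ be the sum of the simple modules. Choose $n\geq 1$ such that
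$$\operatorname{Hom}(F^nS,S[j])=0=\operatorname{Hom}(S[j],F^nS)\qquad(|j|\le1).$$
The minimal projective and injective resolutions of $F^nS_i$ vanish in degrees $-1,0,1$. Since $F^nS_i$ is indecomposable, either both lie in degrees $\le-2$, or both lie in degrees $\ge2$.

There are no extensions in either direction between two simples of different types. By connectedness, all simples have the same type. In the first case the injective resolution of $F^nS$ is bounded, and in the second its projective resolution is bounded. In both cases $\operatorname{Ext}^t(S,S)\cong\operatorname{Hom}(F^nS,F^nS[t])=0$ for $t\gg0$, so the global dimension is finite.

In the first case, $F^n\mathcal D^{\le0}\subseteq\mathcal D^{\le-2}$. In the second, $F^n\mathcal D^{\ge0}\subseteq\mathcal D^{\ge2}$, and hence $F^{-n}\mathcal D^{\le0}\subseteq\mathcal D^{\le-2}$. ∎

With this normalization of $F$, for every $C\in\mathcal D$ and every integer $r$,
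$$F^tC\in\mathcal D^{<-r}\ \text{ for }t\gg0,\qquad F^tC\in\mathcal D^{>r}\ \text{ for }t\ll0.\tag{2.1}$$

From now until the end of §4, assume that $\operatorname{gl.dim}A\le g$ for an integer $g\ge1$. The minimal projective complex of an object with cohomology in degrees $[a,b]$ lies in degrees $[a-g,b]$. In particular,
$$\operatorname{Hom}(\mathcal D^{\ge a},\mathcal D^{<a-g})=0.\tag{2.2}$$

The next lemma is known; compare [HZ, §1].

**Lemma 2.** *Let $Y\to M\to Z\xrightarrow{\xi}Y[1]$ be a triangle with $Y,Z$ indecomposable and $\xi\ne0$.*

*(a) For each indecomposable summand $M'$ of $M$, the components $Y\to M'$ and $M'\to Z$ are nonzero and noninvertible.*

*(b) If $\operatorname{Hom}(Y,Z)=0$, then $M$ is indecomposable or zero.*

*Proof.* (a) If $M'\to Z$ is zero, the inclusion of $M'$ factors through $Y$. Since $Y$ is indecomposable, $Y\to M$ is then a split monomorphism, so $\xi=0$. The other component is dual. An invertible component would also split the triangle.

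(b) An idempotent $e$ of $M$ extends to an endomorphism $(y,e,z)$ of the triangle. Since $y[1]\xi=\xi z$ and $\xi\neq0$, the maps $y,z$ are both invertible or both nilpotent. In the first case $e=1$. In the second, taking a power shows that $(0,e,0)$ is an endomorphism of the triangle, whence $e=e^2=0$. ∎

**Lemma 3.** *Let $E$ be indecomposable.*

*(a) Let $U\to E\to V\to U[1]$ be a triangle. If a nonzero summand $V'$ of $V$ has zero component $V'\to U[1]$, then $E\cong V'$. If a nonzero summand $U'$ of $U$ has zero component $V\to U'[1]$, then $E\cong U'$.*

*(b) Suppose $\tau_{\le a}E\ne0\ne\tau_{>a}E$. Every indecomposable summand of $\tau_{\le a}E$ has cohomology in a degree $>a-g$. Every indecomposable summand of $\tau_{>a}E$ has cohomology in a degree $\le a+g$.*

*Proof.* In (a), the object in question is a direct summand of $E$. Part (b) follows from (a) and (2.2). ∎

A *path* of length $n$ is a sequence $Z_0,\dots,Z_n$ of indecomposables such that, for each $i$, either $\operatorname{Hom}(Z_i,Z_{i+1})\ne0$ or $Z_{i+1}=Z_i[1]$. We need two published results. Suppose that $A$ is connected and not piecewise hereditary.

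**(CR)** There is a path from any indecomposable object to any other.

Indeed, Chen and Ringel [CR, §5] prove that there is a path from $X[1]$ to $X$ for every indecomposable $X$. By Lemma 2(a), a nonzero map $X\to Y$ between indecomposables gives a path from $Y$ to $X[1]$. Thus the existence of a path is a symmetric relation. It has a single equivalence class because $\mathcal D$ is a block [CR, §4.1].

**(HZ)** There are indecomposable objects having cohomology in two degrees arbitrarily far apart.

This is the main theorem of [HZ], since the global dimension is finite.

## 3. Transport along a path

**Definition.** An isomorphism-closed class $\mathcal U$ of indecomposables is *$a$-local* if, whenever $Y\in\mathcal U$ and $X\in\mathcal D$ satisfy $\tau_{\le a}X\cong\tau_{\le a}Y$, the object $X$ has a direct summand in $\mathcal U$.

Taking $X=0$ shows that every member of an $a$-local class has cohomology in a degree $\le a$. Moreover, for an autoequivalence $\Phi$,
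$$\mathcal U\text{ is $a$-local and }\Phi\mathcal D^{\le a}\subseteq\mathcal D^{\le b}\quad\Longrightarrow\quad\Phi\mathcal U\text{ is $b$-local},\tag{3.1}$$
because $\tau_{\le a}\Phi^{-1}X\cong\tau_{\le a}\Phi^{-1}\tau_{\le b}X$. In particular, $\mathcal U[t]$ is $b$-local whenever $b\ge a-t$.

**Proposition 4.** *Let $\mathcal B$ be either $\mathcal D$ or $\mathcal D^{\le0}$, and let $Z_0,\dots,Z_n$ be a path in $\mathcal B$. For every sufficiently negative integer $a$, the following holds for all $a$-local classes $\mathcal U$:*
$$\operatorname{Hom}(\mathcal U\cap\mathcal B,Z_0)\ne0\quad\Longrightarrow\quad\operatorname{Hom}(\mathcal U[t]\cap\mathcal B,Z_n)\ne0\ \text{ for some }0\le t\le n.$$

*Proof.* Since $\mathcal U[1]$ is again $a$-local, we may assume $n=1$. The case $Z_1=Z_0[1]$ is immediate. So put $W=Z_1$ and assume $\operatorname{Hom}(Z_0,W)\ne0$.

Let $|X|$ be the total dimension of the minimal projective complex of $X$. This is additive on direct sums, and $|M|\le|Y|+|Z|$ for every triangle $Y\to M\to Z\to Y[1]$. Set
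$$\mathcal Z=\{Z\in\mathcal B\text{ indecomposable}:\ |Z|\le|Z_0|,\ \operatorname{Hom}(Z,W)\ne0\}.$$
The minimal complex of $Z\in\mathcal Z$ occupies at most $|Z_0|$ consecutive degrees. Its top degree is at least the lowest degree in which $W$ has cohomology. Hence $\mathcal Z\subseteq\mathcal D^{>a}$ for all sufficiently negative $a$.

Fix such an $a$, let $\mathcal U$ satisfy the hypothesis, and suppose that
$$\operatorname{Hom}(\mathcal U\cap\mathcal B,W)=0=\operatorname{Hom}(\mathcal U[1]\cap\mathcal B,W).\tag{3.2}$$
Since $Z_0\in\mathcal Z$, some object of $\mathcal U\cap\mathcal B$ has a nonzero map to an object of $\mathcal Z$. Choose such an object $Y$ with $|Y|$ minimal.

*Claim.* Let $Z\in\mathcal Z$ satisfy $\operatorname{Hom}(Y,Z)\ne0$, and let $w:Z\to W$ be nonzero. Then there are $Z'\in\mathcal Z$ with $\operatorname{Hom}(Y,Z')\ne0$ and a noninvertible map $p:Z'\to Z$ with $wp\ne0$.

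We first show that $\operatorname{Hom}(Z,Y[1])\ne0$. Otherwise, complete a nonzero map $Y\to Z$ to a triangle $Y\to Z\to C\to Y[1]$. By Lemma 2(b), $C$ is indecomposable or zero. Since $\tau_{\le a}(C[-1])\cong\tau_{\le a}Y$, locality gives $C\in\mathcal U[1]\cap\mathcal B$. But $\operatorname{Hom}(Y,W)=0$, so $w$ factors through $C$. This contradicts (3.2).

We can therefore choose a nonsplit triangle
$$Y\to M\to Z\to Y[1].$$
Here $M\in\mathcal B$, and locality gives $M=M_1\oplus M_2$ with $M_1\in\mathcal U$. By Lemma 2(a), $\operatorname{Hom}(M_1,Z)\ne0$. The choice of $Y$ gives $|M_1|\ge|Y|$, and therefore $|M_2|\le|Z|$.

The composite $M\to Z\xrightarrow{w}W$ is nonzero because $\operatorname{Hom}(Y[1],W)=0$. It vanishes on $M_1$ by (3.2). So it is nonzero on an indecomposable summand $Z'$ of $M_2$, and $Z'\in\mathcal Z$. Lemma 2(a) gives the remaining assertions of the claim.

Iterating the claim gives arbitrarily long nonzero composites of noninvertible maps between objects of $\mathcal Z$. Their minimal complexes are indecomposable as complexes and have bounded total dimension. Finitely many bounded complexes may be viewed as modules over one finite-dimensional algebra, so this contradicts the Harada–Sai lemma [ARS, VI.1]. ∎

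## 4. A periodic chain of extensions

In this section $A$ is connected, has global dimension at most $g$, and is not piecewise hereditary. The letters $I,I'$ denote indecomposable injective modules. Recall that $\operatorname{Hom}(X,I[i])=\operatorname{Hom}_A(H^{-i}X,I)$.

**Lemma 5.** *There is an integer $e\ge1$ with the following property. If a $g$-local class $\mathcal U$ contains an object with cohomology in a degree $\ge e$, then $\mathcal U$ is not contained in any $\mathcal D^{\le j}$.*

*Proof.* By (CR), choose a path from $I$ to $I[-1]$ for each $I$. Choose $a$ for which Proposition 4, with $\mathcal B=\mathcal D$, applies to all these paths. Put $e=\max(1,g-a)$.

Suppose $Y\in\mathcal U$ and $H^jY\ne0$, where $j\ge e$. Then $\mathcal U[j]$ is $a$-local, and $\operatorname{Hom}(Y[j],I)\ne0$ for some $I$. Proposition 4 gives $Y'\in\mathcal U$ and $t\ge0$ with $\operatorname{Hom}(Y'[j+t],I[-1])\ne0$. Thus $H^{j+t+1}Y'\ne0$. Now iterate. ∎

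Choose paths from $I$ to $I'[\varepsilon]$ for all $I,I'$ and $\varepsilon\in\{-1,0,1\}$. Fix $c\ge1$ such that they all lie in $\mathcal D^{\le c}$. Shifting and concatenating gives paths *inside $\mathcal D^{\le0}$* from $I[i]$ to $I'[i']$ whenever $i,i'\ge c$.

Call an indecomposable $U$ *accessible* if there is a path inside $\mathcal D^{\le0}$ to $U$ from one, equivalently from each, of the objects $I[i]$ with $i\ge c$. The accessible objects are closed under paths in $\mathcal D^{\le0}$. They include every indecomposable in $\mathcal D^{\le0}$ that has cohomology in a degree $\le-c$. Put
$$\mathcal V=\{X\in\mathcal D:\operatorname{Hom}(U,X)=0\text{ for all accessible }U\}.$$
Testing against shifted projectives shows that $\mathcal V\subseteq\mathcal D^{>-c}$. Also, $X\in\mathcal V$ if and only if $\tau_{\le0}X\in\mathcal V$.

**Lemma 6.** *There are an accessible object $W$ and a $g$-local class $\mathcal L\subseteq\mathcal V$ such that:*

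*(a) $\mathcal L$ is not contained in any $\mathcal D^{\le j}$;*

*(b) if $X\in\mathcal L$, $Y\in\mathcal D^{\le0}$ and $\operatorname{Hom}(Y,W)\ne0$, then $\operatorname{Hom}(X,Y[1])\ne0$.*

*Proof.* By (HZ), choose an indecomposable $E$ with cohomology in a degree $\le-c$ and in a degree $\ge e$. Write $\tau_{\le0}E=U\oplus N$, where $U$ collects the accessible indecomposable summands. Then $N\in\mathcal V$. Form a triangle
$$U\to E\to V\to U[1].$$
By the octahedral axiom, $V$ is an extension of $\tau_{>0}E$ by $N$, so $V\in\mathcal V$. Choose an indecomposable summand $V'$ of $V$ with cohomology in a degree $\ge e$. Since $E\notin\mathcal V$, Lemma 3(a) gives $\operatorname{Hom}(V',U[1])\ne0$.

By (2.2),
$$\operatorname{Hom}(X,Y[1])\cong\operatorname{Hom}(\tau_{\le g}X,Y[1])\qquad(X\in\mathcal D,\ Y\in\mathcal D^{\le0}).\tag{4.1}$$
Hence there are an indecomposable summand $L$ of $\tau_{\le g}V'$ and an accessible $U'$ with $\operatorname{Hom}(L,U'[1])\ne0$. Define
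$$\mathcal L=\{X\in\mathcal V\text{ indecomposable}:\ L\text{ is a direct summand of }\tau_{\le g}X\}.$$
Membership in $\mathcal V$ depends only on $\tau_{\le g}$, so this class is $g$-local by the Krull–Schmidt property. It contains $V'$, so Lemma 5 gives (a).

Let $\mathbb S$ be the Serre functor of $\mathcal D$ [H]. For $Y\in\mathcal D^{\le0}$,
$$\operatorname{Hom}(L,Y[1])^*\cong\operatorname{Hom}\bigl(Y,\tau_{\le0}(\mathbb SL[-1])\bigr).\tag{4.2}$$
Choose an indecomposable summand $W$ of $\tau_{\le0}(\mathbb SL[-1])$ with $\operatorname{Hom}(U',W)\ne0$. Then $W$ is accessible, and (b) follows from (4.1) and (4.2). ∎

**Proposition 7.** *There is an integer $b\ge1$ such that the following holds for all sufficiently large $m$. If $G$ is an autoequivalence with $G\mathcal D^{\le0}\subseteq\mathcal D^{\le-m}$, then there is a periodic sequence $(N_i)_{i\in\mathbb Z}$ of indecomposables such that, with $X_i=G^iN_i$:*

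*(a) $N_i\in\mathcal D^{\le0}\cap G\mathcal D^{>-b}$;*

*(b) $\operatorname{Hom}(X_j[t],X_i)=0$ for $j>i$ and $t\ge0$;*

*(c) $\operatorname{Hom}(X_i,X_{i+1}[1])\ne0$.*

*Proof.* Take $W,\mathcal L$ from Lemma 6. Choose paths in $\mathcal D^{\le0}$ from each $I[i]$, $c\le i<c+g$, to $W$. Let $K$ bound their lengths, and choose $a\le-c$ for which Proposition 4, with $\mathcal B=\mathcal D^{\le0}$, applies to all of them. Put $b=c+K$ and suppose
$$m\ge\max(b,\ g+K-a).$$

Fix $s\in\{0,\dots,K\}$. The class $\mathcal U_s=G\mathcal L[-s]$ is $a$-local by (3.1). By Lemma 6(a), it contains an object $Y\notin\mathcal D^{\le-c}$. By locality, $\tau_{\le-c}Y$ has a summand $Y'\in\mathcal U_s$. By Lemma 3(b), $Y'$ has cohomology in a degree in $(-c-g,-c]$. It therefore has a nonzero map to the first object of one of the chosen paths.

Proposition 4 now gives an integer $\theta(s)\in\{0,\dots,K\}$ and an object
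$$M_s\in G\mathcal L[\theta(s)-s]\cap\mathcal D^{\le0}\qquad\text{with}\qquad\operatorname{Hom}(M_s,W)\ne0.$$
Since $M_s$ belongs to an $a$-local class and $a\le-c$, it is accessible.

The map $\theta$ of the finite set $\{0,\dots,K\}$ to itself has a cycle. Choose a periodic sequence $(s_i)_{i\in\mathbb Z}$ with $s_{i+1}=\theta(s_i)$, and put
$$N_i=M_{s_i}[s_i]\in G\mathcal L[s_{i+1}].$$
Then (a) holds because $\mathcal L\subseteq\mathcal D^{>-c}$.

The equivalence $G^{-i-1}[-s_{i+1}]$ sends $X_i$ into $\mathcal L\subseteq\mathcal V$ and sends $X_{i+1}$ to the accessible object $M_{s_{i+1}}$. This proves (b) for $j=i+1$, and Lemma 6(b) gives (c). For $j\ge i+2$ and $t\geq0$, we have $G^{-i-1}X_j[t]\in\mathcal D^{\le-m}$ and $G^{-i-1}X_i\in\mathcal D^{>-b}$. This proves the rest of (b). ∎

## 5. Proof of Theorem A

Suppose first that $A$ is connected and not piecewise hereditary. We construct a morphism of $\mathcal D/F$ without a weak kernel.

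Normalize $F$ as in Lemma 1, and choose $g\ge\max(1,\operatorname{gl.dim}A)$. Apply Proposition 7 with $m\ge h:=b+g$ and with $G$ a positive power of $F$. Let $p\ge1$ be a period of $(N_i)$, and write $G^p=F^q$.

### Step 1: the morphism

Represent $N_i$ by its minimal projective complex. Let $\sigma_{>-h}N_i$ be the subcomplex of terms of degree $>-h$, and let $\sigma_{\le-h}N_i$ be the quotient. Put
$$U_i=G^i(\sigma_{>-h}N_i),\qquad R_i=G^i\bigl((\sigma_{\le-h}N_i)[-1]\bigr).$$
We obtain triangles
$$R_i\xrightarrow{\alpha_i}U_i\xrightarrow{u_i}X_i\xrightarrow{v_i}R_i[1],\qquad\alpha_{i+p}=G^p\alpha_i.$$
Since $m\ge h$, we have $\operatorname{Hom}(U_i,G^{i+1}\mathcal D^{\le0})=0$. In particular,
$$\operatorname{Hom}(U_i,X_{i+1}[1])=0=\operatorname{Hom}(U_i[1],R_{i+1}[2]).$$
Also $X_i\in G^{i+1}\mathcal D^{>-b}$ and $R_{i+1}[2]\in G^{i+1}\mathcal D^{<-h}$, so $\operatorname{Hom}(X_i,R_{i+1}[2])=0$ by (2.2). Consequently, $\operatorname{Hom}(R_i[1],R_{i+1}[2])=0$.

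Thus every map $X_i\to X_{i+1}[1]$ factors through $v_i$, and the resulting map from $R_i[1]$ lifts along $u_{i+1}[1]$. By Proposition 7(c), there are maps $\beta_i:R_i\to U_{i+1}$ with
$$\delta_i:=(u_{i+1}\beta_i)[1]\circ v_i\ne0.$$
Choose them for $0\le i<p$ and extend by $\beta_{i+p}=G^p\beta_i$.

Put $R=\bigoplus_{i=0}^{p-1}R_i$ and $U=\bigoplus_{i=0}^{p-1}U_i$. Since $U_p=F^qU_0$, the maps $\alpha_i,\beta_i$ with $0\le i<p$ are the components of a morphism
$$f:R\longrightarrow U\quad\text{in }\mathcal D/F.$$

### Step 2: its cone

Represent $R_i,U_i$ by minimal projective complexes and $\alpha_i,\beta_i$ by chain maps. Let $T$ be the mapping cone of
$$\varphi=\alpha+\beta:\ \bigoplus_{i\in\mathbb Z}R_i\longrightarrow\bigoplus_{i\in\mathbb Z}U_i.$$
By (2.1), only finitely many indices contribute to each degree of $T$. Write $\tau_r=\tau_{\ge-r}\tau_{\le r}$.

*Claim.* For every $r\ge g$, the object $\tau_rT$ has an indecomposable summand with cohomology both in a degree $>r-g$ and in a degree $<g-r$.

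The terms with index at least $i$ form a subcomplex of $T$. Let $T_{i,j}$ be the subquotient formed by the indices in $[i,j]$. Then $T_{i,i}\cong X_i$, and for $i<j$ there are triangles
$$T_{i+1,j}\to T_{i,j}\to X_i\to T_{i+1,j}[1],\qquad X_j\to T_{i,j}\to T_{i,j-1}\to X_j[1].$$
By Proposition 7(b), $\operatorname{Hom}(T_{i+1,j}[1],X_i)=0=\operatorname{Hom}(X_j[1],T_{i,j-1})$. Hence the maps $T_{i,j}\to X_i$ and $X_j\to T_{i,j}$ are nonzero.

The connecting map of the first triangle is nonzero, since its composite with $T_{i+1,j}[1]\to X_{i+1}[1]$ is $\pm\delta_i$. Moreover, $\operatorname{Hom}(T_{i+1,j},X_i)=0$. Lemma 2(b) and induction on $j-i$ show that every $T_{i,j}$ is indecomposable.

Take $n$ so large that $E=T_{-n,n}$ agrees with $T$ in degrees $[-r-1,r+1]$, and that $X_n\in\mathcal D^{<-r}$ and $X_{-n}\in\mathcal D^{>r}$. The nonzero maps $X_n\to E$ and $E\to X_{-n}$ show that $E$ has cohomology below $-r$ and above $r$.

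Choose an indecomposable summand $E'$ of $\tau_{\le r}E$ with cohomology below $-r$. By Lemma 3(b), it also has cohomology above $r-g$. Next choose an indecomposable summand $E''$ of $\tau_{\ge-r}E'$ with cohomology above $r-g$. By the same lemma, it has cohomology below $g-r$. Since $E''$ is a summand of $\tau_rE=\tau_rT$, the claim follows.

### Step 3: there is no weak kernel

We work in the unbounded derived category of all $A$-modules, in which the objects of $\mathcal D$ are compact. For $Y\in\mathcal D$, put $\widetilde Y=\bigoplus_tF^tY$. Then
$$\operatorname{Hom}(X,\widetilde Y)=\operatorname{Hom}_{\mathcal D/F}(X,Y)\qquad(X\in\mathcal D).$$
A morphism $Y\to Y'$ in $\mathcal D/F$ induces a morphism $\widetilde Y\to\widetilde Y'$ by taking all $F$-translates of its components. This is compatible with composition. The morphism $\widetilde f:\widetilde R\to\widetilde U$ decomposes according to the residue of $t$ modulo $q$, and its summand for residue zero is $\varphi$.

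Suppose that $Z\to R$ is a weak kernel of $f$. Projection gives a map $z:\widetilde Z\to\bigoplus R_i$ with $\varphi z=0$. Every map from an object of $\mathcal D$ to $\bigoplus R_i$ that is killed by $\varphi$ factors through $z$. In the triangle
$$\bigoplus R_i\xrightarrow{\varphi}\bigoplus U_i\xrightarrow{u}T\xrightarrow{v}\bigoplus R_i[1],$$
write $z[1]=vz'$ with $z':\widetilde Z[1]\to T$.

Let $x:X\to T$ be any map with $X\in\mathcal D$. Then $vx=z[1]\circ y$ for some $y$, so $x-z'y$ factors through $u$. By compactness, $x$ factors through a finite sum of objects $F^tC$, where
$$C=Z[1]\oplus U.$$

By (2.1), choose $r\ge g$ so large that each $F^tC$ lies in $\mathcal D^{\le r-g}$ or in $\mathcal D^{\ge g-r}$. Take for $x$ the inclusion of the bounded subcomplex
$$0\to T^{-r-1}\to\cdots\to T^{r-1}\to\ker d^r\to0.$$
Then $\tau_rx$ is invertible. Hence $\tau_rT$ is a direct summand of a finite sum of objects $\tau_rF^tC$. By the Krull–Schmidt property, each indecomposable summand of $\tau_rT$ lies in $\mathcal D^{\le r-g}$ or in $\mathcal D^{\ge g-r}$. This contradicts Step 2, and proves the first assertion of Theorem A for connected $A$.

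### Step 4: completion of the proof

In general, $F$ permutes the blocks $\mathcal D_j$ of $\mathcal D$. Let $t_j\ge1$ be minimal with $F^{t_j}\mathcal D_j=\mathcal D_j$. Then $\mathcal D_j/F^{t_j}$ is equivalent to a direct factor of $\mathcal D/F$. It inherits Hom-finiteness and the existence of weak kernels, so the connected case applies to each block.

This proves (4)⇒(1). The implications (2)⇒(3)⇒(4) are immediate.

For (1)⇒(2), identify $\mathcal D$ with $D^b(\mathcal H)$, where $\mathcal H$ is hereditary. For indecomposable $X$, define $\ell(X)$ by $X\in\mathcal H[\ell(X)]$. Keller [K, §§4–6] proves (2) for standard $F$ under two conditions:

- for each indecomposable $X\in\mathcal H$, only finitely many $F^tX$ lie in $\mathcal H$;
- there is an integer $N$ such that every $F$-orbit of indecomposables contains an object with $0\le\ell\le N$.

Both are automatic here. The simple modules lie in finitely many shifts of $\mathcal H$, so the aisle of each of the two t-structures is contained in a shift of the other. It follows that $|\ell(FX)-\ell(X)|$ is uniformly bounded. Applying (2.1) to each block also gives
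$$|\ell(F^tX)|\to\infty\quad\text{as }t\to\pm\infty,\tag{5.1}$$
with $\ell(F^tX)$ of opposite signs at the two ends. These two facts imply Keller's conditions. ∎

## 6. Proofs of Theorems B and C

**Proof of Theorem C.** By Yamaura's theorem [Y], there is a triangle equivalence $\underline{\operatorname{mod}}^{\mathbb Z}\Lambda\simeq D^b(\operatorname{mod}\Gamma)$ for a finite-dimensional algebra $\Gamma$. Let $F$ correspond to the grading shift. The standard decomposition
$$\underline{\operatorname{Hom}}_\Lambda(M,N)=\bigoplus_t\underline{\operatorname{Hom}}^{\mathbb Z}_\Lambda(M,N(t))$$
embeds $D^b(\operatorname{mod}\Gamma)/F$ fully faithfully in the Hom-finite triangulated category $\underline{\operatorname{mod}}\,\Lambda$. If (1) holds, this embedding is an equivalence, and Theorem A gives (2).

Assume (2). Let $M$ be an indecomposable nonprojective graded module with lowest degree $0$ and highest degree $d$. It has a simple quotient $S$ and a simple submodule $S'(-d)$, where $S,S'$ are concentrated in degree zero. Both maps are nonzero in the stable category. Since $\mathcal H$ is hereditary, $|\ell(S)-\ell(S'(-d))|\le2$. There are only finitely many choices of $S,S'$, so (5.1) bounds $d$. There are also only finitely many indecomposable projectives up to shift. This proves (3).

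Finally, (3) says that the $\mathbb Z$-covering of $\Lambda$ is locally support-finite. Its push-down functor is then dense by [DLS], which is (1). ∎

**Proof of Theorem B.** For (3), apply Theorem A to $F=[n]$.

For (2), the cluster category is the triangulated hull of $\mathcal D/\mathbb S[-2]$. It is Hom-finite when $A$ is $\tau_2$-finite [Am], so Theorem A applies.

For (1), grade $A\ltimes A^*$ by putting $A$ in degree $0$ and $A^*$ in degree $1$. Its graded modules are the $\widehat A$-modules, and push-down forgets the grading. Finite strong global dimension implies density by [Sk] and [DLS].

Conversely, suppose that every finite-dimensional $(A\ltimes A^*)$-module is gradable. It suffices to show that $\operatorname{gl.dim}A<\infty$. Indeed, Happel's equivalence $\underline{\operatorname{mod}}\,\widehat A\simeq\mathcal D$ [H, II.4] and Theorem C then show that $A$ is piecewise hereditary, and hence has finite strong global dimension.

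We may assume that $A$ is basic. Use left modules, and fix a complete set of primitive orthogonal idempotents. If the global dimension is infinite, there are members $e_1,\dots,e_n$ of this set with
$$e_{i+1}(\operatorname{rad}A)e_i\ne0\qquad(i\in\mathbb Z/n).$$
Choose $n\ge1$ minimal. Put $e=\sum e_i$, $B=eAe$ and $J=\operatorname{rad}B$. We have $B\ltimes B^*=e(A\ltimes A^*)e$, and each module over this corner algebra has the form $eM$ for an $(A\ltimes A^*)$-module $M$. Hence all finite-dimensional $(B\ltimes B^*)$-modules are gradable.

Every simple $B$-module embeds in $J$. For $n=1$, this holds because $B$ is local and $J\ne0$. For $n\ge2$, minimality gives $e_jJe_i\ne0$ exactly when $j=i+1$. Thus $J^2=0$, and the semisimple module $J$ contains every simple.

It follows that each left module
$$(B^*/B^*J)e_i\cong\bigl(e_i\operatorname{soc}({}_BB)\bigr)^*$$
is nonzero, and so has a nonzero map to $J$. We can therefore choose a $B$-linear map $\psi:B^*\to J$ that kills $B^*J$ and is nonzero on every $B^*e_i$. Make $B$ into a $(B\ltimes B^*)$-module by
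$$(y,\lambda)\cdot x=yx+\psi(\lambda x).$$
This is an action because $\psi(B^*J)=0$.

Suppose this module has a grading. Its highest component is a nonzero direct summand of ${}_BB$ annihilated by $B^*$. This summand contains an element $x\notin J$. Since $B$ is basic, $Bx+J$ contains some $e_i$. Then
$$0=\psi(B^*x)=\psi\bigl(B^*(Bx+J)\bigr)\supseteq\psi(B^*e_i)\ne0,$$
a contradiction. Hence $\operatorname{gl.dim}A<\infty$. ∎
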